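\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\step}[2]{\bigskip\noindent{\bf #1 step.} {\em #2}\par\medskip}

\title{One-dimensional symmetry of asymptotically flat\\ phase transitions in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and Main Results}

De Giorgi asked whether a bounded solution of $\Delta u+u-u^3=0$ in $\R^m$, $m\le 8$, must depend on a single variable if it is monotone in some direction. This was proved for $m=2$ in \cite{gg} and for $m=3$ in \cite{ac}, and it fails for $m\ge 9$ \cite{dkw}. Savin \cite{s} proved it for $m\le 8$ when $u$ tends to $\pm1$ in the direction of monotonicity. The core of his work is a theorem valid in every dimension: an energy minimizer whose interface is flat at infinity is one-dimensional (see \cite{w} for another proof). Stable solutions in $\R^3$ have just been classified \cite{cf,ll}, and the preprint \cite{o} announces the full conjecture.

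Much less is known in the Heisenberg group $\HH^n$. Birindelli and Prajapat \cite{bp} proved one-dimensional symmetry when $u$ tends to $\pm1$ \emph{uniformly} in a horizontal direction. Birindelli and Lanconelli \cite{bl} constructed a solution which increases from $-1$ to $1$ along the center and is not one-dimensional. Birindelli and Valdinoci \cite{bv} obtained density estimates for minimizers. Stable solutions were studied in \cite{fv,bfv}, under additional sign and growth conditions. For minimal hypersurfaces, the stable $C^2$ surfaces of $\HH^1$ are classified in \cite{hrr}, while for $n\ge2$ there are smooth minimizing intrinsic graphs which are not flat \cite{gv}.

Here we prove Savin's flatness theorem in every Heisenberg group. There are two obstacles. Savin's proof uses an Alexandrov--Bakelman--Pucci estimate, for which no substitute is known in $\HH^n$. Moreover, for $n=1$ the limit problem has no improvement of flatness: the cones $t=2xy+\lambda x|x|$ minimize the perimeter \cite{msv,r}, and they tend to a vertical plane as $\lambda\to\infty$. In $\HH^1$ we therefore argue globally. We show that every stable solution which is not one-dimensional behaves like the example of \cite{bl}, and that it cannot be flat at infinity.

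Let us fix the notation. Points of $\HH^n$ are $\xi=(z,t)=(x,y,t)\in\R^n\times\R^n\times\R$, with
\[
\xi_0\circ\xi=\big(z_0+z,\ t_0+t+2(x\cdot y_0-y\cdot x_0)\big),\qquad \delta_R\xi=(Rz,R^2t).
\]
The left invariant fields $X_j=\partial_{x_j}+2y_j\partial_t$ and $Y_j=\partial_{y_j}-2x_j\partial_t$ define the horizontal gradient $\nabla$, the horizontal divergence $\dv$ and the Kohn Laplacian $\Delta=\dv\nabla$. The gauge $|\xi|=(|z|^4+t^2)^{1/4}$ satisfies the triangle inequality and $|\nabla|\xi||\le1$. Its open balls are denoted by $B_r(\xi)$, and $B_r=B_r(0)$. We put $N=2n+1$, so that $|B_r|=c\,r^{N+1}$.

The equation
\begin{equation}\label{ac}
\Delta u+u-u^3=0,\qquad |u|\le 1\quad\mbox{in }\HH^n
\end{equation}
has energy density $E(u)=\frac12|\nabla u|^2+G(u)$, where $G(u)=\frac14(1-u^2)^2$. Its solutions are smooth, with $|\nabla u|\le C$, and $|u|<1$ unless $u\equiv\pm1$. A solution is a \emph{minimizer} if $\int (E(u+\phi)-E(u))\ge0$ for all Lipschitz $\phi$ with compact support. Comparison with a function equal to $1$ in $B_r$ and to $u$ outside $B_{r+1}$ shows that minimizers satisfy
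\begin{equation}\label{en}
\int_{B_r}E(u)\le Cr^N\qquad(r\ge1).
\end{equation}
Let $h(s)=\tanh(s/\sqrt2)$. We call $u$ \emph{planar} if $u=h(e\cdot z+c)$ for a unit vector $e\in\R^{2n}$ and some $c\in\R$.

\begin{thm}\label{t1}
Let $n\ge1$ and let $u$ be a minimizer in $\HH^n$. Suppose that $u\circ\delta_{R_k}\to\sgn(e\cdot z)$ in $L^1_{\rm loc}$, for a unit vector $e$ and some sequence $R_k\to\infty$. Then $u$ is planar.
\end{thm}

A solution of $\Delta u+f(u)=0$ is \emph{stable} if $\int f'(u)\phi^2\le\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty$. Minimizers are stable, and so are solutions with a positive derivative along a right invariant field \cite{bfv}. The next theorem assumes no energy growth.

\begin{thm}\label{t2}
Let $f\in C^2(\R)$ and let $u$ be a bounded, nonconstant, stable solution of $\Delta u+f(u)=0$ in $\HH^1$.

{\rm (a)} Either $u=U(e\cdot z)$ with $U'>0$, or $\partial_tu$ never vanishes.

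{\rm (b)} If $u$ solves \eqref{ac} and $\partial_tu>0$, then $u(z,t)\to\pm1$ as $t\to\pm\infty$ and $u$ is a minimizer. Moreover, there is $c>0$ such that $\int_{B_R}\partial_tu\ge cR^2$ for all large $R$.
\end{thm}

A solution which is monotone in $t$ satisfies $\int_{B_R}|\partial_tu|\le CR^{2n}$. In low dimensions, symmetry can fail only if the vertical variation is at least of this order.

\begin{cor}\label{c1}
Let $n\le3$. A nonconstant minimizer $u$ in $\HH^n$ is planar if and only if
\[
\liminf_{R\to\infty}R^{-2n}\int_{B_R}|\partial_tu|=0 .
\]
\end{cor}

\noindent{\bf Proof.} Necessity is clear, and for $n=1$ sufficiency follows from Theorem \ref{t2}. Let $n=2,3$. Take radii realizing the lower limit, and divide them by factors tending slowly to infinity. This gives $R_k\to\infty$ such that $\partial_t(u\circ\delta_{R_k})\to0$ in $L^1_{\rm loc}$.

By $\Gamma$-convergence \cite{ms,bv}, a subsequence of $u\circ\delta_{R_k}$ tends in $L^1_{\rm loc}$ to $2\cdot{\bf 1}_D-1$, where $D$ locally minimizes the horizontal perimeter. By \eqref{pos} below $u$ has a zero, so by \eqref{dens} neither $D$ nor its complement is negligible. We have $D=D_0\times\R$. The set $D_0$ minimizes the perimeter in $\R^{2n}$, because replacing $D_0$ by a competitor for $|t|<\ell$ creates top and bottom faces whose perimeter does not depend on $\ell$. Since $2n\le 7$, $D_0$ is a half-space \cite{si}, and Theorem \ref{t1} applies. \hfill$\Box$

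\medskip
\noindent{\bf Remark 1.1} The restriction $n\le3$ is sharp. For $n\ge4$ there is a nonplanar minimizer $U$ in $\R^{2n}$ \cite{lww}, and $U(z)$ is a minimizer in $\HH^n$ as well. To see this, fix a ball of $\R^{2n}$ and minimize, in the cylinder above it, among functions with a given period in $t$ and boundary values $U$. The set of minimizers is closed under maxima and under translations in $t$, so its largest element does not depend on $t$. Thus $U$ minimizes for every period.

\medskip
\noindent{\bf Remark 1.2} We do not know whether Theorem \ref{t2}(a) holds for \eqref{ac} in $\HH^2$ and $\HH^3$. By the previous remark it fails for $n\ge4$.

\section{Proof of Theorem \ref{t1} for $n\ge2$.}

We follow Savin's scheme of improving the flatness by compactness. His measure estimate is replaced by an iteration of De Giorgi type, related to the density estimates of \cite{cc,bv}. The idea of using the isoperimetric inequality on vertical slices comes from Monti and Vittone \cite{mv}.

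In this section $u$ is a minimizer with $|u|<1$. We write $x=x_1$ and $\nabla=(X_1,\nabla')$. The subgroup $\WW=\{x=0\}$ is isomorphic to $\R\times\HH^{n-1}$. Since $n\ge2$, it is a Carnot group of homogeneous dimension $N$, with horizontal gradient $\nabla'$ and sub-Laplacian $\Delta_\WW$.

Define the functions $a$, $\varpi$ and $\Phi$ by
\[
u=h(x-a),\qquad \varpi=h'(x-a)^2=2G(u),\qquad \Phi(s)=\int_0^s\sqrt{2G}.
\]
Then
\begin{equation}\label{id}
\nabla\Phi(u)=\varpi\,(e_1-\nabla a),\qquad E(u)=\tfrac12\varpi|\nabla a|^2+X_1\Phi(u)\ge|\nabla\Phi(u)| .
\end{equation}
For a number or a function $\psi$ we set
\begin{equation}\label{F}
w_\psi=\big(h(x-\psi)-u\big)_+,\qquad
F_\psi=\big(\Phi(h(x-\psi))-\Phi(u)\big)_+=\int_\psi^\infty{\bf 1}_{\{a>\kappa\}}h'(x-\kappa)^2d\kappa .
\end{equation}
Both are positive exactly on $\{a>\psi\}$, and $F_\psi\le w_\psi$.

\step{First}{Decay away from the zero set.}

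We claim that
\begin{equation}\label{pos}
u>0\ \mbox{ in }B_r(\xi)\quad\Longrightarrow\quad u(\xi)^2\ge1-Cr^{-2}.
\end{equation}
Take $\xi=0$, $q=|\cdot|^4/r^4$ and $\chi=(1-q)^2$. In $B_r$ we have $\Delta\chi=r^{-4}|z|^2(32q-c_n(1-q))\ge-Cr^{-2}\chi$. After decreasing $r$ slightly, $\chi/u$ has an interior maximum. At that point $\Delta\chi\le-(1-u^2)\chi$, so $u^2\ge1-Cr^{-2}$ there. As $\chi\le1=\chi(0)$, \eqref{pos} follows.

Fix $L_0$ such that $u>0$ in $B_{L_0}(\xi)$ implies $u(\xi)\ge\frac9{10}$. Let $h(L)=\frac9{10}$, and for $k\in\R$ put
\[
Z_k=\{a>k\}\cap\{u<\tfrac9{10}\}\cap\{x>k-L\}.
\]
For concentric balls and $r,\rho\ge1$ we have
\begin{equation}\label{tail}
\int_{B_r}w_k\le4|Z_k\cap B_{r+\rho}|+C(r+\rho)^{N+1}e^{-c\rho}.
\end{equation}
Indeed, on $\{a>k\}\setminus Z_k$ the values $u$ and $h(x-k)$ both lie in $[\frac9{10},1]$ or both lie in $[-1,-\frac9{10}]$, where $G''\ge1$. Since $G''\ge-1$ everywhere, Kato's inequality gives $\Delta w_k\ge w_k-4\cdot{\bf 1}_{Z_k}$. Let $m(s)=\int_{B_s}w_k-4|Z_k\cap B_{r+\rho}|$. Testing with a cutoff between $B_s$ and $B_{s+1}$ gives $m(s)\le C(m(s+1)-m(s))$ for $r\le s\le r+\rho-1$. Hence $m(s)\le\frac{C}{1+C}m(s+1)$, and iteration proves \eqref{tail}.

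\step{Second}{Comparison with curved fronts, and a Sobolev inequality.}

Let $\psi$ and $\eta$ be Lipschitz, where $\eta$ has compact support, $0\le\eta\le1$ and $|\nabla\eta|\le1$. Put
\[
b=h(x-\psi),\qquad {\cal R}=C\Big(1+\sup_{{\rm supp}\,\eta}|\nabla\psi|\Big)\int_{\{0<\eta<1\}}w_\psi .
\]
On $\{a>\psi\}$ the competitor $u+\eta w_\psi$ has gradient $(1-\eta)\nabla u+\eta\nabla b+w_\psi\nabla\eta$. The square is convex and $G$ is Lipschitz on $[-1,1]$, so minimality gives
\begin{equation}\label{cmp1}
\int_{\{a>\psi\}}\eta\,E(u)\le\int_{\{a>\psi\}}\eta\,E(b)+{\cal R}.
\end{equation}
Apply \eqref{id} to $u$ and to $b$, and note that $|\int\eta X_1F_\psi|=|\int F_\psi X_1\eta|\le{\cal R}$. With a larger constant in ${\cal R}$ we get
\begin{equation}\label{cmp2}
\int_{\{a>\psi\}}\eta\,\varpi|\nabla a|^2\le\int_{\{a>\psi\}}\eta\,h'(x-\psi)^2|\nabla\psi|^2+{\cal R}.
\end{equation}

Next, every Lipschitz $F\ge0$ with compact support satisfies
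\begin{equation}\label{sob}
\int F^{1+1/N}\le C\Big(\int|X_1F|\Big)^{1/N}\int|\nabla'F| .
\end{equation}
Each slice $\{x=s\}$ is a left translate of $\WW$, so on it $\|F\|_{N/(N-1)}\le C\|\nabla'F\|_1$ by the Sobolev inequality of $\WW$ \cite{vsc}. By H\"older's inequality, $\int_{\{x=s\}}F^{1+1/N}\le C(\int_{\{x=s\}}F)^{1/N}\int_{\{x=s\}}|\nabla'F|$. Since $\int_{\{x=s\}}F\le\int|X_1F|$, integration in $s$ gives \eqref{sob}.

\step{Third}{For every $\gamma\in(0,1)$ there are $\iota,\theta_1>0$, depending only on $n$ and $\gamma$, with the following property. Let $\theta_1\le\theta\le2r$ and $k\in\R$. If $u>0$ in $B_r(\xi_0)\cap\{x\ge k+\theta\}$ and
\[
\big|B_r(\xi_0)\cap\{x>k\}\cap\{u<\tfrac9{10}\}\big|\le\iota\,\theta r^N,
\]
then $u>0$ in $B_{r/2}(\xi_0)\cap\{x\ge k+\gamma\theta\}$.}

We may assume $\xi_0=0$. Taking $\theta_1$ large makes both $\theta$ and $r$ large. For $1\le j\le j_*:=\lceil2\log_2r\rceil+1$ let
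\[
r_j=\frac r2+\frac r{4j},\qquad k_j=k+\gamma\theta\Big(\frac12-\frac1{4j}\Big),\qquad V_j=|Z_{k_j}\cap B_{r_j}| .
\]
Then $V_1\le\iota\theta r^N$. Suppose that $u\le0$ at a point of $B_{r/2}\cap\{x\ge k+\gamma\theta\}$. By the gradient bound, a ball of fixed radius about that point lies in each $Z_{k_j}\cap B_{r_j}$. Thus
\begin{equation}\label{low}
V_j\ge c_1>0\qquad(1\le j\le j_*).
\end{equation}

Fix $j<j_*$. Put $\eps=\theta/r$, $\rho=(r_j-r_{j+1})/4$, $\tau=(k_{j+1}-k_j)/3$ and $B^m=B_{r_{j+1}+m\rho}$. Note that $\rho\ge cr/j^2$ and $\tau\ge c\theta/j^2$. By \eqref{low}, errors of size $Cr^Ce^{-c\rho}$ are smaller than $V_j/\theta$, and we absorb them without further mention. From \eqref{tail},
\begin{equation}\label{I}
\int_{B^3}F_{k_j}\le CV_j .
\end{equation}
By the positivity hypothesis $Z_{k+2\theta}$ does not meet $B^4$, so $\int_{B^3}w_{k+2\theta}$ is an error of the above size.

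Take cutoffs $\chi,\eta$ with values in $[0,1]$ and gradients at most $1/\rho$. We require $\chi=0$ in $B^1$ and $\chi=1$ outside $B^2$, while $\eta=1$ in $B^2$ and $\eta=0$ outside $B^3$. For $0<\kappa<\tau$ let $\psi=k_j+\kappa+2\theta\chi$. Then $|\nabla\psi|\le Cj^2\eps$, and $w_\psi\le w_{k+2\theta}$ where $0<\eta<1$. Since $\varpi\le2E(u)$, \eqref{cmp1} and \eqref{cmp2} give
\[
\int_{B^1\cap\{a>k_j+\tau\}}\varpi\big(1+\eps^{-2}|\nabla a|^2\big)\le Cj^4\int_{B^3\cap\{a>\psi\}}h'(x-\psi)^2+\frac{V_j}\theta .
\]
Average over $\kappa$. By \eqref{F} and \eqref{I}, the left side is at most $Cj^6V_j/\theta$. For the same reason there is $l\in(k_j+\tau,k_j+2\tau)$ with $\int_{B^1\cap\{a>l\}}h'(x-l)^2\le Cj^2V_j/\theta$.

On $\{a>l\}$ we have $\nabla F_l=h'(x-l)^2e_1-\varpi(e_1-\nabla a)$, and $2|\nabla a|\le\eps(1+\eps^{-2}|\nabla a|^2)$. If $F$ is the product of $F_l$ and a cutoff between $B^0$ and $B^1$, it follows that
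\[
\int|X_1F|\le Cj^6\,\frac{V_j}\theta,\qquad\int|\nabla'F|\le Cj^6\,\frac{V_j}r .
\]
On $Z_{k_{j+1}}$, the function $F_l$ is the integral of $h'^2$ over an interval of length at least $\tau$ which meets $(-L,L)$. Hence $F_l\ge c/j^2$ there. By \eqref{sob}, the numbers $\iota_j=V_j/(\theta r^N)$ satisfy
\[
\iota_{j+1}\le Cj^{16}\iota_j^{1+1/N}.
\]
If $\iota$ is small, induction gives $\iota_j\le2^{-N(j-1)}\iota$. Then $V_{j_*}\le2\iota r^{1-N}$, which contradicts \eqref{low}. This proves the claim.

The choice $\theta=2r$, $k=x(\xi_0)-r$, $\gamma=\frac14$ recovers a density estimate: for large $r$,
\begin{equation}\label{dens}
\big|B_r(\xi_0)\cap\{u<\tfrac9{10}\}\big|\le c\,r^{N+1}\quad\Longrightarrow\quad u>0\ \mbox{ in }B_{r/2}(\xi_0).
\end{equation}

\step{Fourth}{Compactness of flat minimizers.}

We say that $u$ is \emph{$(\theta,R)$-flat in the direction $e$} if $u>0$ in $B_R\cap\{e\cdot z\ge\theta\}$ and $u<0$ in $B_R\cap\{e\cdot z\le-\theta\}$. Consider minimizers $u_i$ which are $(\theta_i,R_i)$-flat in the direction $e_1$, with
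\[
u_i(0)=0,\qquad\theta_i\to\infty,\qquad\eps_i=\theta_i/R_i\to0 .
\]
We omit the index $i$. The map $u\mapsto-u(-z,t)$ preserves these assumptions and exchanges the two phases, so each one-sided estimate has a symmetric counterpart.

We use the coordinates $\xi=\delta_R\zeta\circ(\theta se_1)$, where $s\in\R$ and $\zeta=(z',t)\in\WW$. In them $d\xi=\theta R^Nds\,d\zeta$ and
\begin{equation}\label{vf}
\theta X_1=\partial_s,\qquad RY_1=\partial_{y_1}-4\eps s\,\partial_t,
\end{equation}
while for $j\ge2$ the fields $RX_j$, $RY_j$ become the corresponding fields of $\WW$. Let $\Omega=\{\zeta\in\WW:|\zeta|<\frac14\}$.

Apply \eqref{cmp2} with $\psi=0$ in $B_{R/2}$, $\psi=2\theta$ outside $B_{0.6R}$ and $|\nabla\psi|\le C\eps$, and with a cutoff $\eta$ between $B_{0.6R}$ and $B_{0.7R}$. By \eqref{tail}, ${\cal R}$ is exponentially small in $R$. Since $X_1(x-\psi)\ge\frac12$, we have $\int_{B_R}h'(x-\psi)^2\le CR^N$. Adding the symmetric estimate on $\{a<0\}$, we get
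\begin{equation}\label{exc}
\int_{B_{R/2}}\varpi|\nabla a|^2\le C\eps^2R^N .
\end{equation}

Regard $U=\Phi(u)$ as a function on $(-3,3)\times\Omega$. By \eqref{en}, \eqref{id} and \eqref{exc}, the functions $\partial_sU$ and $R\nabla'\Phi(u)$ are bounded in $L^1(ds\,d\zeta)$. The sequence $U$ is therefore precompact in $L^1$. Indeed, a group mollification at scale $\sigma$ in the variables of $\HH^{n-1}$ changes $U$ by $O(\sigma)$ in $L^1_{\rm loc}$, and for fixed $\sigma$ the mollified functions are bounded in the Euclidean $W^{1,1}_{\rm loc}$, by \eqref{vf}.

By \eqref{en}, $\int G(u)\,ds\,d\zeta\le C/\theta\to0$. Also $\partial_sU\ge-\frac14\theta\varpi|\nabla a|^2$, so $\int(\partial_sU)_-\,ds\,d\zeta\le C\eps^2\to0$. Hence, along a subsequence,
\begin{equation}\label{L1}
u\to\sgn(s-A(\zeta))\quad\mbox{in }L^1((-3,3)\times\Omega)
\end{equation}
for a measurable function $A$ with $|A|\le1$.

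Consider the limits $(s,\zeta)\in[-1,1]\times\Omega$ of zeros of $u_i$ along further subsequences. They form a relatively closed set, which meets every line $\R\times\{\zeta\}$. Let $A^+(\zeta)$ and $A^-(\zeta)$ be the largest and the smallest $s$ in it above $\zeta$. Then $A^+$ is upper semicontinuous, $A^-$ is lower semicontinuous, and $A^-\le A^+$. If a continuous function $\psi_0$ exceeds $A^+$ on a compact set $K$, then for large $i$
\begin{equation}\label{above}
u>0\quad\mbox{in }B_R\cap\{\zeta\in K,\ s\ge\psi_0(\zeta)\}.
\end{equation}

Write $D_\sigma(\zeta_0)$ for the gauge balls of $\WW$. For $\zeta_0\in\Omega$ and $m\in\R$ we claim that
\begin{equation}\label{leb}
\int_{D_\sigma(\zeta_0)}(A-m)_+=o(\sigma^N)\ \mbox{ as }\sigma\to0\quad\Longrightarrow\quad A^+(\zeta_0)\le m .
\end{equation}
The hypothesis forces $m\ge-1$. Fix $\gamma$, and use the third step in $B_{\sigma R}(\delta_R\zeta_0)$ with $k=m\theta$ and with $2\theta$ in place of $\theta$. For large $i$, the set to be measured lies in $\{m<s\le2,\ \zeta\in D_{2\sigma}(\zeta_0)\}$. By \eqref{L1} its measure is at most $\theta R^N\big(\int_{D_{2\sigma}(\zeta_0)}(A-m)_++o(1)\big)$. So the third step applies when $\sigma$ is small and $i$ is large, and it gives $A^+(\zeta_0)\le m+2\gamma$. This proves \eqref{leb}.

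Applying \eqref{leb} and its counterpart at the Lebesgue points of $A$, we obtain $A^+=A=A^-$ almost everywhere.

\step{Fifth}{$A^+=A^-$ everywhere in $\Omega$, and this function is $\Delta_\WW$-harmonic.}

We first show that $A^+-\psi_0$ cannot have a strict local maximum at $\zeta_0$ if $\psi_0$ is smooth and $\Delta_\WW\psi_0(\zeta_0)<0$. Suppose it does. Choose $\sigma$ small and add a constant to $\psi_0$, so that
\[
A^+(\zeta_0)>\psi_0(\zeta_0),\qquad A^+<\psi_0\ \mbox{ on }\overline{D_{2\sigma}}\setminus D_\sigma,\qquad\Delta_\WW\psi_0<0\ \mbox{ on }\overline{D_{2\sigma}},
\]
where the balls are centered at $\zeta_0$. Put $\psi=\theta\psi_0(\zeta)$ and $\eta=\eta_1(\zeta)\eta_2(x/R)$. Here $\eta_1$ is a cutoff between $D_\sigma$ and $D_{2\sigma}$, and $\eta_2$ is a cutoff between $[-\beta,\beta]$ and $[-2\beta,2\beta]$. Let ${\bf n}=\nabla(x-\psi)/|\nabla(x-\psi)|$. By \eqref{vf}, $X_1\psi=0$ and $|\nabla\psi|\le C\eps$. Since $\eps s=x/R$, we can fix $\beta$ so small that, for large $i$,
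\[
\dv{\bf n}=-\Delta\psi+O(\eps\theta R^{-2})\ge c\,\theta R^{-2}\quad\mbox{on }{\rm supp}\,\eta .
\]

The error ${\cal R}$ of the second step is exponentially small in $R$. To see this, cover $\{0<\eta<1\}$ by a bounded number of balls, of radii proportional to $R$, of the following two kinds.
\begin{itemize}
\item Balls centered on $\{x=0\}$, near which $A^+<m'<m<\psi_0$ for two constants $m',m$. There $w_\psi\le w_{m\theta}$, and by \eqref{above} the set $Z_{m\theta}$ misses the doubled ball.
\item Balls whose doubles lie in $\{|x|\ge cR\}$. There $w_\psi\le w_k$ with $k=-\theta\max|\psi_0|$, and by flatness $Z_k$ misses the doubled ball.
\end{itemize}
In both cases \eqref{tail} gives the required bound.

Now $E(u)\ge\nabla\Phi(u)\cdot{\bf n}$, whereas
\[
E(b)-\nabla\Phi(b)\cdot{\bf n}=\tfrac12h'(x-\psi)^2\big(|\nabla(x-\psi)|-1\big)^2\le C\eps^4h'(x-\psi)^2 .
\]
Thus \eqref{cmp1} gives $-\int\eta\,\nabla F_\psi\cdot{\bf n}\le C\eps^4R^N$. Integrating by parts, we find
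\[
\int\eta F_\psi\le C\eps^2\,\theta R^N .
\]
By \eqref{L1}, this means that $A\le\psi_0$ almost everywhere in $D_\sigma$. Then \eqref{leb} gives $A^+(\zeta_0)\le\psi_0(\zeta_0)$, a contradiction.

It follows that $A^+$ is subharmonic. Indeed, suppose that a harmonic function $H$ dominates $A^+$ on the boundary of a relatively compact open subset of $\Omega$, but not inside. For small $\mu>0$, the function $A^+-H+\mu|z'|^2$ has an interior maximum point $\zeta_0$. Then $\psi_0=H-\mu|z'|^2+|\zeta-\zeta_0|_{\rm Eucl}^4$ is a test function of the excluded kind. Symmetrically, $A^-$ is superharmonic.

On a Carnot group, subharmonic functions lie below their solid means ${\cal M}_\sigma$, which are averages against a density, and continuous functions equal to their means are smooth and harmonic \cite[Chapters 5 and 8]{blu}. The chain $A^+\le{\cal M}_\sigma A^+={\cal M}_\sigma A^-\le A^-\le A^+$ completes this step. From now on $A$ denotes the harmonic function $A^+=A^-$.

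\step{Last}{There are $\lambda\in(0,1)$ and $\eps_0,\theta_0>0$, depending only on $n$, with the following property. If $u(0)=0$ and $u$ is $(\theta,R)$-flat with $\theta_0\le\theta\le\eps_0R$, then $u$ is $(\lambda\theta/2,\lambda R)$-flat in some direction.}

By interior estimates, a harmonic function $A$ in $\Omega$ with $|A|\le1$ and $A(0)=0$ satisfies $|A(\zeta)-p\cdot z'|\le C_*|\zeta|^2$ for $|\zeta|\le\frac18$, where $p=\nabla'A(0)$. Fix $\lambda\le\frac1{16}$ with $16C_*\lambda\le1$.

If the claim fails for this $\lambda$, then after unitary rotations we have a sequence of counterexamples as in the fourth step. Points of $B_{\lambda R}$ have $|\zeta|\le2\lambda$, and there $|A-p\cdot z'|\le\lambda/4$. Apply \eqref{above} and its counterpart with $p\cdot z'\pm\lambda/3$. For large $i$ they show that $u$ is $(\lambda\theta/2,\lambda R)$-flat in the direction of $e_1-\eps p$. This is a contradiction.

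\medskip
Now let $u$ be as in Theorem \ref{t1}. A left translation does not change the limit of $u\circ\delta_{R_k}$, so we assume $u(0)=0$. By \eqref{dens}, applied to $u$ and $-u$, the function $u$ is $(\theta_k,R_k)$-flat with $\theta_k\ge\theta_0$ and $\theta_k/R_k\to0$. Apply the claim repeatedly until the width drops below $\theta_0$. The ratio of width to radius decreases each time, so the final radius is at least $\lambda\theta_0R_k/(2\theta_k)$, which tends to infinity.

Passing to a limit $e'$ of the directions, we find that $\pm u>0$ on $\{\pm e'\cdot z>\theta_0\}$. By \eqref{pos}, $u\to\pm1$ uniformly as $e'\cdot z\to\pm\infty$. The theorem of Birindelli and Prajapat \cite{bp} states that such a solution of \eqref{ac} depends only on $e'\cdot z$. Hence $u$ is planar. \hfill$\Box$

\section{Proof of Theorem \ref{t2}, and of Theorem \ref{t1} for $n=1$.}

Write $X,Y$ for the horizontal fields of $\HH^1$, and let $T=[X,Y]=-4\partial_t$ and $J(c_1,c_2)=(-c_2,c_1)$. Put
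\[
p=\nabla u,\qquad g=|p|,\qquad v=Tu,\qquad{\cal L}=\Delta+f'(u).
\]
By the estimates of Folland and Stein \cite{fs}, $u$ has bounded horizontal derivatives up to order three. The functions $p$ and $v$, and all solutions of ${\cal L}\varphi=0$, are $C^1$ and have continuous second horizontal derivatives. Commuting derivatives in the equation gives
\begin{equation}\label{lin}
{\cal L}v=0,\qquad{\cal L}p=2J\nabla v .
\end{equation}

We use the Liouville method of \cite{bcn}, which requires $\int_{B_R}v^2$ to grow roughly like $R^2$. The obvious bound is $R^4$. The first two steps recover the missing powers.

\step{First}{A divergence identity.}

There is $\varphi>0$ with ${\cal L}\varphi=0$ and $|\nabla\varphi|\le C_0\varphi$, where $C_0\ge1$. This is the usual consequence of stability. One solves the coercive problem ${\cal L}\varphi_k=\varphi_k/k$ in $B_k$ with boundary value $1$, divides the positive solution by $\varphi_k(0)$, and lets $k\to\infty$. Harnack's inequality \cite{cgl} and the interior estimates give both the convergence and the gradient bound.

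Define
\[
\sigma=\frac v\varphi,\qquad W=\frac p\varphi,\qquad\nu=\varphi|\nabla\sigma|,\qquad P=\tfrac12\varphi^2\nabla|W|^2 .
\]
Let $M$ be the matrix given by $Me=\varphi\,(e\cdot\nabla)W-vJe$ for $e\in\R^2$, and let $|M|$ be its Hilbert--Schmidt norm. The functions $g,v,\nu,P,M$ are bounded. We have
\begin{equation}\label{curl}
\varphi(XW_2-YW_1)=v+Jp\cdot\nabla\log\varphi ,
\end{equation}
and therefore
\[
|M|^2=\varphi^2|\nabla W|^2-2v\varphi(XW_2-YW_1)+2v^2=\varphi^2|\nabla W|^2-2v\,Jp\cdot\nabla\log\varphi .
\]
On the other hand, \eqref{lin} gives $\dv P=\varphi^2|\nabla W|^2-2Jp\cdot\nabla v$. The last term has no sign, and it is the one on which a sign condition is imposed in \cite{fv}. Writing $\nabla v=\varphi\nabla\sigma+v\nabla\log\varphi$, we obtain the first of the identities
\begin{equation}\label{key}
\dv P=|M|^2-2\varphi\,Jp\cdot\nabla\sigma,\qquad\dv(\varphi^2\nabla\sigma)=0 .
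\end{equation}
The second follows from ${\cal L}v={\cal L}\varphi=0$.

Note also that $P\cdot e=p\cdot Me-v\,Jp\cdot e$, and that $e_2\cdot Me_1-e_1\cdot Me_2=-v+Jp\cdot\nabla\log\varphi$ by \eqref{curl}. Hence
\begin{equation}\label{pt}
\big||P|-g|v|\big|\le g|M|,\qquad|v|\le\sqrt2\,|M|+C_0g .
\end{equation}

\step{Second}{Let $\lambda\ge2$, and let $\omega>0$ be an integrable $C^1$ function with $|\nabla\omega|\le\omega/(48\lambda)$. Then}
\begin{equation}\label{int}
\int v^2\omega\le C\log\lambda\int\big(\lambda^{-2}g^2+\lambda^2\nu^2\big)\omega .
\end{equation}

Since $v=Xp_2-Yp_1$ vanishes almost everywhere on $\{g=0\}$, we work on $\{g>0\}$. There we put $\alpha=|v|/g=|\sigma|/|W|$ and $m=|P|/g=\varphi|\nabla|W||$. Let $\vartheta=1/\log(2C_0\lambda)$, and define
\[
\kappa(s)=\frac1{\lambda s}{\bf 1}_{\{s>1/\lambda\}}+\vartheta\,{\bf 1}_{\{1/\lambda<s\le2C_0\}},\qquad K=1+\int_\alpha^\infty\kappa(s)\frac{ds}s .
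\]
Then $0\le\kappa\le2$ and $1\le K\le3$. Below, $\kappa$ stands for $\kappa(\alpha)$. Almost everywhere $\nabla K=\kappa\,(\nabla\log|W|-\nabla\log|\sigma|)$, so that
\[
P\cdot\nabla K\ge\kappa\,(m^2-\lambda m\nu)\ge\tfrac12\kappa m^2-\lambda^2\nu^2 .
\]

Test the first identity in \eqref{key} with $K\omega\,\chi(|W|)$, where $\chi$ is nondecreasing, vanishes near $0$ and has values in $[0,1]$. A cutoff at infinity is harmless, since $\omega$ is integrable. The term containing $\chi'$ can be dropped, because $P\cdot\nabla|W|\ge0$. Letting $\chi\uparrow1$ and using \eqref{pt}, we get
\[
\int_{\{g>0\}}\big(|M|^2+\tfrac12\kappa m^2\big)\omega\le\int_{\{g>0\}}\Big(\frac{g(|M|+|v|)}{16\lambda}+6g\nu+\lambda^2\nu^2\Big)\omega .
\]
By \eqref{pt}, $\kappa v^2\le2\kappa m^2+4|M|^2$. So the bracket on the left is at least $\frac12|M|^2+\frac18\kappa v^2$. On the right, $g|v|/\lambda\le g^2/\lambda^2+\kappa v^2$, by the definition of $\kappa$. Young's inequality now gives
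\[
\int_{\{g>0\}}\big(|M|^2+\kappa v^2\big)\omega\le C\int\big(\lambda^{-2}g^2+\lambda^2\nu^2\big)\omega .
\]
Finally, $v^2\le g^2/\lambda^2$ where $\alpha\le1/\lambda$, and $v^2\le\kappa v^2/\vartheta$ where $1/\lambda<\alpha\le2C_0$. Where $\alpha>2C_0$, \eqref{pt} gives $v^2\le8|M|^2$. This proves \eqref{int}.

\step{Third}{The function $\sigma$ is constant, and {\rm (a)} holds.}

Let $\omega_R=(1+|\xi|^4/R^4)^{-2}$. A direct computation gives
\[
\int\omega_R=CR^4,\qquad|\nabla\omega_R|\le\frac8R\,\omega_R,\qquad\frac{|\nabla\omega_R|^2}{\omega_R}\le\frac4R\,\partial_R\omega_R .
\]
Put $I(R)=\int v^2\omega_R$ and $S(R)=\int\nu^2\omega_R$. Testing the second identity in \eqref{key} with $\sigma\omega_R$ gives $S\le\int|v|\nu|\nabla\omega_R|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cac}
S\le64R^{-2}I\le CR^2,\qquad S^2\le4R^{-1}I\,S' .
\end{equation}
Choose $\lambda=\frac1{384}R\,(1+S)^{-1/4}$, which is at least $2$ for large $R$. Then \eqref{int} yields
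\[
I\le CR^2\log R\,(1+S)^{1/2}.
\]
Suppose that $\nu\not\equiv0$. Then $S$ is positive and nondecreasing, and \eqref{cac} gives
\[
S^{-3/2}S'\ge\frac c{R\log R}\qquad\mbox{for large }R .
\]
The left side is integrable at infinity and the right side is not. Hence $\nu\equiv0$, and $v$ is a constant multiple of $\varphi$.

If the constant is not zero, then $\partial_tu$ never vanishes. Otherwise $u=u(z)$. The test functions $\phi(z)\chi(t/k)$, with $k\to\infty$, show that $u$ is then stable in $\R^2$. A bounded stable solution in $\R^2$ is constant or equals $U(e\cdot z)$ with $U'>0$ \cite{bcn,ac,d}. This proves (a).

\medskip
From now on the equation is \eqref{ac}, and $\chi(s)=\min\{1,(2-|s|)_+\}$.

\step{Fourth}{A solution of \eqref{ac} in $\HH^1$ with $-1<u\le h(e\cdot z+c)$ is planar.}

This is a counterpart of the Euclidean half-space theorems of \cite{hl}. We may assume $u\le h(x)$. Define $a\ge0$ and $\varpi$ as in Section 2. Since $h''=-\sqrt2\,hh'$, the equation becomes $\dv(\varpi\nabla a)=\sqrt2\,u\,\varpi|\nabla a|^2$. Put $\varrho=\varpi e^{-2a}$. Then
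\[
-\dv(\varrho\nabla a)=(2-\sqrt2u)\varrho|\nabla a|^2\ge\tfrac12\varrho|\nabla a|^2,\qquad\varrho\le8e^{-2|x-a|-2a}\le8e^{-2|x|}.
\]
Let $s=t-2xy$, so that $Xs=0$ and $Ys=-4x$. The cutoff $\eta=\chi(x/R)\chi(y/R)\chi(s/R)$ satisfies $|\nabla\eta|^2\le C(1+x^2)R^{-2}$. Hence $\int\varrho|\nabla\eta|^2\le C$, uniformly in $R$. Testing with $\eta^2$ gives
\[
\int\varrho|\nabla a|^2\eta^2\le C\Big(\int_{\{\eta<1\}}\varrho|\nabla a|^2\eta^2\Big)^{1/2}.
\]
So $\int\varrho|\nabla a|^2$ is finite, and letting $R\to\infty$ shows that it is zero. Thus $a$ is constant.

\step{Fifth}{If $\partial_tu>0$, then $u\to\pm1$ as $t\to\pm\infty$, and $u$ is a minimizer.}

The limits $u^\pm(z)$ are stable solutions in $\R^2$, so each of them is planar or equal to $\pm1$. Since $u^-<u<u^+$, the fourth step, applied to $u$ and to $-u$, excludes planar limits. Hence $u^\pm=\pm1$.

Minimality follows from the calibration of \cite{aac}. By truncation and approximation it suffices to treat competitors with $|u+\phi|<1$. Write $u_r(z,t)=u(z,t+r)$. Then $(u+\phi)(\xi)=u_{s(\xi)}(\xi)$ for a Lipschitz function $s$ with compact support, and
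\[
E(u+\phi)-E(u)=\dv\int_0^{s}\partial_ru_r\,\nabla u_r\,dr+\tfrac12\,\partial_tu(z,t+s)^2\,|\nabla s|^2 .
\]
The right side has nonnegative integral.

\step{Last}{The lower bound in {\rm (b)}, and Theorem \ref{t1} for $n=1$.}

Changing the sign of $u$, we may assume $v>0$. We use the first step with $\varphi=v$, so that $\dv P=|M|^2$. Put $\zeta=W-Jz$. Then $|M|=v|\nabla\zeta|$. The components of $v\zeta$ are the derivatives of $u$ along the right invariant fields $X+yT$ and $Y-xT$. These fields commute with $\Delta$, so $\dv(v^2\nabla\zeta_j)=0$.

The map $\zeta$ is not constant. Otherwise $u$ would be annihilated by $X+(y-\zeta_1)T$ and $Y-(x+\zeta_2)T$, and hence by their bracket $-T$. By strict convexity, the continuous function $\mu=\dv\big(v^2\nabla\sqrt{1+|\zeta|^2}\big)$ is then nonnegative and not identically zero. We test it with
\[
\psi=\chi(|\zeta|/R)\,\chi(|W|/R)\,\chi(\hat t/R^2),\qquad\hat t=t-2z\cdot\zeta .
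\]
The support of $\psi$ lies in $B_{5R}\cap\{|W|\le2R\}$, and $\psi=1$ on any given ball once $R$ is large. We have $\nabla\hat t=-2W-2\sum_jz_j\nabla\zeta_j$ and $|\nabla W|\le|\nabla\zeta|+\sqrt2$. Hence $|\nabla\psi|\le C(|\nabla\zeta|/R+|W|/R^2)$. With $K=(1+|W|^2/R^2)^{-1/4}$ we obtain, for large $R$,
\begin{equation}\label{flux}
0<c\le\int\mu\psi\le\int v^2|\nabla\zeta||\nabla\psi|\le\frac CR\int_{B_{5R}}K\big(|M|^2+R^{-2}g^2\big).
\end{equation}

Let $V=\int_{B_{10R}}v$. Monotonicity in $t$ gives $V\le CR^2$. By \eqref{pt},
\[
-P\cdot\nabla K=\frac{K|P|^2}{2(R^2v^2+g^2)}\le K\Big(\frac34|M|^2+\frac{3g^2}{2R^2}\Big).
\]
Test $\dv P=|M|^2$ with $K\eta^2$, where $\eta$ is a cutoff between $B_{5R}$ and $B_{10R}$. Using $|P|\le g(|M|+v)$, we get
\[
\int_{B_{5R}}K|M|^2\le\frac C{R^2}\int_{B_{10R}}Kg^2+\frac{CV}R .
\]
Now $Kg^2\le R^{1/2}v^{1/2}g^{3/2}$, and $\int_{B_{10R}}g^3\le CR^3$ by \eqref{en}. Therefore $\int_{B_{10R}}Kg^2\le CR^2V^{1/2}$. Since also $V/R\le CV^{1/2}$, \eqref{flux} becomes $c\le CV^{1/2}/R$. This completes the proof of Theorem \ref{t2}.

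\medskip
Finally, let $u$ satisfy the hypotheses of Theorem \ref{t1} with $n=1$. It is stable and nonconstant. If it is not planar, then by (a) we may assume $\partial_tu>0$. Take $\phi\in C_c^\infty$ with $\phi\ge{\bf 1}_{B_1}$. Then
\[
R_k^{-2}\int_{B_{R_k}}\partial_tu\le\int\phi\,\partial_t(u\circ\delta_{R_k})\longrightarrow-\int\sgn(e\cdot z)\,\partial_t\phi=0,
\]
which contradicts (b). Hence $u$ is planar. \hfill$\Box$

\end{document}
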